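# Node-weighted Steiner tree and forest within ln k + O(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(\ln k+3.7)$-approximation for node-weighted Steiner tree and Steiner forest with $k$ terminals. The leading constant is optimal unless P = NP. This closes the gap between the set cover threshold and the $(1.35+\varepsilon)\ln k$ bound of Guha and Khuller (1999). The guarantee holds against the standard LP relaxation, and $k$ may be replaced by the maximum degree $\Delta$. The same method gives the optimal leading constant for prize-collecting Steiner forest and for minimum-weight connected dominating set, and it improves the ratio for node-weighted survivable network design.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with $n$ vertices, maximum degree $\Delta$ and vertex costs $c:V\to\mathbb Q_{\ge0}$. In *node-weighted Steiner tree* we are given $k$ terminals and want a cheapest $X\subseteq V$ such that $G[X]$ connects them. In *node-weighted Steiner forest* only prescribed pairs of terminals must be connected. Edge costs can be modelled by subdividing edges.

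### Previous results

Klein and Ravi [KR] gave a $2\ln k$-approximation for both problems. Guha and Khuller [GK] improved this to $(1.35+\varepsilon)\ln k$ for trees. They also gave a $1.6103\ln k$ algorithm that extends to forests and to 0–1 proper functions. They reached leading constant 1 only for unit costs. The lower bound, inherited from set cover, is $(1-\varepsilon)\ln k$ [DS].

To my knowledge these upper bounds have not been improved. Later algorithms, including those of [BHL] and of the 2026 paper [KLLY], extend logarithmic guarantees to other settings without lowering the constant.

### New results

Put $d=\min(k,\Delta)$. We assume $d\ge2$, since the problems are otherwise trivial. Define
$$\alpha(d)=3+\ln\bigl(2(d-1)\bigr)<\ln d+3.7 .$$
All our algorithms are deterministic and run in polynomial time.

**Theorem 1.** Node-weighted Steiner tree, Steiner forest and, more generally, network design with a 0–1 proper function have an $\alpha(d)$-approximation. The solution costs at most $\alpha(d)$ times the optimum of the standard cut relaxation.

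**Theorem 2.** Node-weighted prize-collecting Steiner forest has a $(\ln d+4.7)$-approximation.

**Theorem 3.** Minimum-weight connected $m$-fold dominating set has a $(\ln(\Delta+m-1)+5.1)$-approximation. In particular, minimum-weight connected dominating set has a $(\ln\Delta+5.1)$-approximation.

**Theorem 4.** Node-weighted survivable network design with edge-connectivity requirements at most $r_{\max}$ has an $r_{\max}\,\alpha(d)$-approximation.

In the following table, $H_j$ is the $j$th harmonic number.

| Node-weighted problem | Best previous ratio | This paper |
|---|---|---|
| Steiner tree | $(1.35+\varepsilon)\ln k$ [GK] | $\ln d+3.7$ |
| Steiner forest, proper functions | $1.6103\ln k$ [GK] | $\ln d+3.7$ |
| Prize-collecting forest with $h$ pairs | $2H_{2h}$ [BHL] | $\ln d+4.7$, where $d\le 2h$ |
| Connected dominating set | $(1.35+\varepsilon)\ln n$ [GK]; $2H_\Delta$ [ZR+] | $\ln\Delta+5.1$ |
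| Connected $m$-fold dominating set | $2H_{\Delta+m-1}$ [ZR+] | $\ln(\Delta+m-1)+5.1$ |
| Survivable network design | $3r_{\max}H_k$ [N] | $r_{\max}(\ln d+3.7)$ |

For Steiner tree and forest, their prize-collecting version, and connected dominating set, the leading constant 1 is optimal unless P = NP (Section 8). We do not claim that Theorem 4 or the additive constants are optimal. For small parameters the earlier bounds can be better.

### The idea

We start from the analysis of Zhou, Zhang, Huang and Du [ZZHD] for unweighted 3-connected dominating sets. They run a greedy algorithm on a potential that satisfies the usual greedy inequality only up to an error of $O(1)$ per optimal vertex. They shift the potential by $O(\mathrm{OPT})$ to absorb this error, and they pay for the last $O(\mathrm{OPT})$ units of potential at a constant rate. The error then affects only the additive term of the ratio, and not the coefficient of the logarithm. An earlier form of this device appears in [R+].

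Steiner problems have an error of the same kind. A vertex that touches $j$ components reduces their number by only $j-1$. Spider algorithms pay for this multiplicatively, through the factor $j/(j-1)$. To pay for it additively when there are costs, we need the error at a vertex $v$ to be $c(v)$ rather than 1.

We achieve this by integrating a component count over a growth process in which each vertex $v$ is on the boundary for total time at most $c(v)$. The greedy algorithm then buys single vertices, with no connecting paths. A final pruning step connects everything at a cost of at most twice the remaining potential.

Moat growing, reverse deletion and the degree-counting argument come from [AKR, GW, WGMV]. Our growth process charges a vertex at rate one however many moats it touches, so it does not produce a feasible dual solution. Greedily improving a crude solution is in the spirit of Zelikovsky's relative greedy method [Z]. The plan of first buying shortcut vertices and then arguing as in the edge-weighted case also appears in [KLLY], where randomized rounding gives $O(\log k)$.

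**Notation.** We write $S+v$ for $S\cup\{v\}$ and $x(U)$ for $\sum_{v\in U}x_v$. The set of vertices outside $U$ with a neighbour in $U$ is $\Gamma(U)$.

## 2. The algorithm and the main lemma

Let $\mathcal F\subseteq2^V$ be a family of *feasible* sets that contains $V$ and is closed under taking supersets. An application supplies three things:

- a rule that selects a nonempty *boundary* $L_i\subseteq V\setminus W_i$ for each infeasible set $W_i$ arising below;
- a function $p_i:2^V\to\mathbb Z_{\ge0}$ for each growth step $i$;
- a constant $\beta\ge1$.

The algorithm has three stages.

**Grow.** Give each vertex $v$ the residual cost $c(v)$, and let $W_1$ be the set of vertices of cost zero. While $W_i\notin\mathcal F$, let $\varepsilon_i$ be the least residual cost in $L_i$. Subtract $\varepsilon_i$ from the residual cost of every vertex of $L_i$, and let $W_{i+1}$ be the set of vertices of residual cost zero.

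This stops after $q\le n$ steps with $W_{q+1}\in\mathcal F$, and
$$\sum_{i:\,v\in L_i}\varepsilon_i\le c(v)\quad\text{for all }v,\qquad\text{with equality for }v\in W_{q+1}.\tag{1}$$

**Buy.** Define
$$\Phi(S)=\sum_{i=1}^q\varepsilon_i\,p_i(S),\qquad \rho(S)=\max_{v:\,c(v)>0}\frac{\Phi(S)-\Phi(S+v)}{c(v)},$$
where an empty maximum is 0. Start with $S=\emptyset$. While $\rho(S)>1/\beta$, add to $S$ a vertex that attains the maximum.

**Prune.** Start with $F=S\cup W_{q+1}$. For $i=q,q-1,\dots,1$, examine the vertices of $W_{i+1}\setminus(W_i\cup S)$ one at a time, and delete each one whose removal leaves $F$ feasible. Output $F$.

The output is feasible. The running time is polynomial whenever feasibility, $L_i$ and $p_i$ can be computed in polynomial time.

**Lemma 5.** Write $g_i(S,v)=p_i(S)-p_i(S+v)$. Suppose that $M\ge1$ and $x\in\mathbb R^V_{\ge0}$ satisfy the following for all $i\le q$ and all $S\subseteq V$.

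- **(A)** $0\le g_i(S,v)\le M$ for $v\in L_i$, and $g_i(S,v)=0$ for $v\notin L_i$.
- **(B)** $p_i(S)\le x(L_i)+\sum_v x_v\,g_i(S,v)$.
- **(C)** If $X=W_i\cup S$ and $A\subseteq V\setminus X$ is inclusion-minimal with $X\cup A\in\mathcal F$, then $|A\cap L_i|\le\beta\,p_i(S)$.

Then the output satisfies
$$c(F)\le\bigl(\beta+1+\ln(\beta M)\bigr)\sum_v c(v)x_v .$$

The algorithm does not need to know $x$.

*Proof.* Let $z=\sum_v c(v)x_v$, and let $S^*$ be the set bought in the second stage.

**Step 1: $c(F)\le c(S^*)+\beta\Phi(S^*)$.** Fix $i$, and put $X=W_i\cup S^*$ and $A=F\setminus X$. The set $X\cup A$ contains $F$, so it is feasible.

Let $v\in A$. When $v$ was examined, no vertex of $X$ had been deleted, so the current set contained $X\cup A$. Removing $v$ from the current set would have made it infeasible. Hence $(X\cup A)-v$ is infeasible too.

Thus $A$ is minimal and (C) applies. Since $L_i\cap W_i=\emptyset$, we have $(F\setminus S^*)\cap L_i=A\cap L_i$. Since $F\setminus S^*\subseteq W_{q+1}$, the equality in (1) gives
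$$c(F\setminus S^*)=\sum_i\varepsilon_i\,|(F\setminus S^*)\cap L_i|\le\beta\sum_i\varepsilon_i\,p_i(S^*)=\beta\Phi(S^*).$$

**Step 2: the shifted greedy inequality.** By (A) and (1),
$$0\le\Phi(S)-\Phi(S+v)\le Mc(v).$$
So $\rho(S)\le M$. Moreover $\Phi(S)-\Phi(S+v)\le\rho(S)c(v)$ for every $v$, including those of cost zero.

Multiply (B) by $\varepsilon_i$ and sum over $i$. By (1), $\sum_i\varepsilon_i\,x(L_i)\le z$. Therefore
$$\Phi(S)\le z+\sum_v x_v\bigl(\Phi(S)-\Phi(S+v)\bigr)\le z+\rho(S)\,z.\tag{2}$$
In particular,
$$\Phi(\emptyset)\le(1+M)z\qquad\text{and}\qquad\Phi(S^*)\le(1+1/\beta)z.\tag{3}$$

**Step 3: integration.** If $z=0$, then (2) gives $\Phi\equiv0$, so $S^*=\emptyset$ and $c(F)=0$. Otherwise define the nonincreasing function
$$w(y)=\begin{cases}\beta,&0\le y\le(1+1/\beta)z,\\[2pt] z/(y-z),&y>(1+1/\beta)z.\end{cases}$$
Suppose the algorithm adds $v$ to $S$. Then $1/\rho(S)<\beta$, and together with (2) this gives $1/\rho(S)\le w(\Phi(S))$. Hence
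$$c(v)=\frac{\Phi(S)-\Phi(S+v)}{\rho(S)}\le\int_{\Phi(S+v)}^{\Phi(S)}w(y)\,dy .$$
By (3) we also have $\beta\Phi(S^*)=\int_0^{\Phi(S^*)}w(y)\,dy$. Summing and using Step 1,
$$c(F)\le\int_0^{(1+M)z}w(y)\,dy=(\beta+1)z+z\ln(\beta M).\qquad\blacksquare$$

## 3. Moats and clusters

Theorems 1 and 4 use the same functions $p_i$. At step $i$ we will have a nonempty family $\mathcal C_i$ of pairwise disjoint subsets of $W_i$, called *moats*, each containing a terminal. Put
$$\partial K=\Gamma(K)\setminus W_i,\qquad L_i=\bigcup_{K\in\mathcal C_i}\partial K .$$
Given $S\subseteq V$, form a graph on $\mathcal C_i$ by joining $K$ and $K'$ whenever $\partial K\cap\partial K'\cap S\ne\emptyset$. Call its components *clusters*, and let $p_i(S)$ be the number of clusters.

**Lemma 6.** Condition (A) holds with $M=d-1$. Condition (B) holds for every $x\ge0$ such that $x(\partial K)\ge1$ for all moats $K$.

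*Proof.* Let $j(v)$ be the number of clusters that contain a moat $K$ with $v\in\partial K$. If $v\notin L_i$, then $j(v)=0$ and $g_i(S,v)=0$.

Let $v\in L_i$. Adding $v$ to $S$ merges exactly these $j(v)\ge1$ clusters, so $g_i(S,v)=j(v)-1$. This includes the case $v\in S$, where $j(v)=1$. The moats are disjoint and contain terminals, so $j(v)\le\min(k,\deg v)\le d$. This proves (A).

The boundaries of the moats in any one cluster have a union of $x$-weight at least 1. Therefore
$$p_i(S)\le\sum_{v\in L_i}x_v\,j(v)=x(L_i)+\sum_v x_v\,g_i(S,v).\qquad\blacksquare$$

For (C) we use a standard degree count.

**Lemma 7.** Suppose that $p$ nodes of a forest are marked, including every node of degree one. Then the degrees of the marked nodes sum to at most $2p$.

*Proof.* Discard the isolated nodes. The sum of $\deg-2$ over the remaining nodes is at most 0, and each unmarked node contributes a nonnegative term. $\blacksquare$

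## 4. Steiner tree and forest: proof of Theorem 1

A function $f:2^V\to\{0,1\}$ is *proper* if

- $f(\emptyset)=0$;
- $f(U)=f(V\setminus U)$ for all $U$;
- $f(U\cup U')\le\max(f(U),f(U'))$ for all disjoint $U,U'$.

We assume that $f$ can be evaluated in polynomial time. The set of terminals is $R=\{v:f(\{v\})=1\}$, and $k=|R|$.

Call $U$ *neutral* if $f(U)=0$. Disjoint unions and complements of neutral sets are neutral. In particular, every set of nonterminals is neutral. Also, if $U'\subseteq U$ are both neutral, then so is $U\setminus U'$, because it is the complement of $U'\cup(V\setminus U)$.

A set $X$ is *feasible* if $R\subseteq X$ and every component of $G[X]$ is neutral. We assume that $V$ is feasible. Steiner forest is the case in which $f(U)=1$ exactly when $U$ separates some demand pair. Steiner tree is a special case of Steiner forest.

If $X$ is feasible and $X'\supseteq X$, then each component of $G[X']$ is a disjoint union of components of $G[X]$ and nonterminals. So supersets of feasible sets are feasible.

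The standard relaxation is
$$\min\sum_v c(v)x_v\quad\text{s.t.}\quad x(\Gamma(U))\ge1\ \text{ if } f(U)=1,\qquad x_v\ge1\ \text{ for } v\in R,\qquad x\ge0.\tag{LP}$$
To see that it is a relaxation, let $X$ be feasible and suppose $X\cap\Gamma(U)=\emptyset$. Then $U$ is a disjoint union of components of $G[X]$ and nonterminals, so $U$ is neutral.

Every integral or fractional solution pays for $R$, so we may assume $c(R)=0$. Then $R\subseteq W_1$.

**The moats.** Let $\mathcal C_i$ consist of the non-neutral components of $G[W_i]$. Each moat $K$ contains a terminal, and $\partial K=\Gamma(K)$. So every feasible solution $x$ of (LP) has $x(\partial K)\ge1$, and in particular $L_i\neq\emptyset$. Lemma 6 gives (A) and (B).

**Condition (C) with $\beta=2$.** Let $X=W_i\cup S$, and let $A\subseteq V\setminus X$ be minimal with $X\cup A$ feasible.

Obtain a graph $Q$ from $G[X\cup A]$ by contracting each component of $G[X]$ to a node. Mark the nodes that contain a moat of $\mathcal C_i$. All moats of one cluster lie in the same component of $G[X]$, so at most $p_i(S)$ nodes are marked. Every unmarked node represents a disjoint union of neutral components of $G[W_i]$ and nonterminals, and hence a neutral set.

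For each $v\in A\cap L_i$ choose one edge $e_v$ from $v$ to a marked node. These edges form disjoint stars. Extend them to a forest $T$ that contains a spanning tree of each component of $Q$. Now repeatedly delete from $T$ an unmarked node of degree at most one, until there is none. Let $T'$ be the resulting forest, and let $A'\subseteq A$ be the set of vertices of $A$ that survive.

We claim that $X\cup A'$ is feasible. Let $Z$ be a component of $G[X\cup A]$, so $Z$ is neutral. The deleted nodes inside $Z$ represent disjoint neutral sets. Hence the surviving nodes inside $Z$ represent a neutral set $Z'$. This set is empty or connected, because the surviving nodes form a subtree.

Therefore $X\cup A'$ is partitioned into connected neutral sets, namely the nonempty sets $Z'$ and the components of $G[X]$ whose nodes were deleted. Each component of $G[X\cup A']$ is a union of some of these parts, so it is neutral. This proves the claim.

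By minimality, $A'=A$. Marked nodes are never deleted, so every edge $e_v$ lies in $T'$. These edges are distinct, and each is incident to a marked node. Lemma 7 applied to $T'$ gives $|A\cap L_i|\le2p_i(S)$.

Lemma 5 with $\beta=2$, $M=d-1$ and an optimal solution $x$ of (LP) now proves Theorem 1. $\blacksquare$

## 5. Penalties: proof of Theorem 2

Each pair $(s_j,t_j)$, with $s_j\ne t_j$, now has a penalty $\pi_j\ge0$. A set $X$ pays $c(X)$ plus the penalties of the pairs that are not connected in $G[X]$. Because Theorem 1 is relative to the LP, standard threshold rounding applies.

Attach a new leaf of cost zero to each terminal, and move the demands to these leaves. The optimum is unchanged and the maximum degree is at most $\Delta+1$. So Theorem 1 applies to any subset of the pairs, with ratio at most $a=\alpha(d+1)=3+\ln(2d)$.

Solve the relaxation
$$\min\ \sum_v c(v)x_v+\sum_j\pi_jy_j\quad\text{s.t.}\quad x(\Gamma(U))+y_j\ge1\ \text{ whenever $U$ separates pair $j$},$$
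with $x,y\ge0$ and $x_v\ge1$ on the new leaves. Its constraints can be separated by minimum vertex cut computations.

Give up every pair with $y_j\ge1/(a+1)$. This costs at most $(a+1)\sum_j\pi_jy_j$. The vector $(1+1/a)x$ is feasible for (LP) on the remaining pairs, so Theorem 1 connects them at cost at most $(a+1)\sum_v c(v)x_v$. The ratio is at most $a+1<\ln d+4.7$. $\blacksquare$

## 6. Connected domination: proof of Theorem 3

Let $G$ be connected with $n\ge2$, and let $m\ge1$. A set $X$ is feasible if $G[X]$ is connected and every vertex outside $X$ has at least $m$ neighbours in $X$. Supersets of feasible sets are feasible.

Let $\kappa(X)$ be the number of components of $G[X]$. Define the *deficit* of a vertex $u$ by
$$\delta_X(u)=\begin{cases}\max\bigl(0,\;m-|\Gamma(\{u\})\cap X|\bigr),&u\notin X,\\ 0,&u\in X.\end{cases}$$
Put
$$D(X)=\sum_u\delta_X(u),\qquad P(X)=\kappa(X)+D(X)-1 .$$
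This is the usual potential for the problem; see, for example, [ZR+]. It is nonnegative, and it is zero on feasible sets. Run the algorithm with
$$L_i=V\setminus W_i,\qquad p_i(S)=P(W_i\cup S),\qquad\beta=3 .$$
Below, $X=W_i\cup S$.

**Condition (A).** For $v\in X$ we have $g_i(S,v)=0$. For $v\notin X$, let $j(v)$ be the sum of three quantities:

- the number of components of $G[X]$ adjacent to $v$;
- the number of neighbours of $v$ with positive deficit;
- the deficit $\delta_X(v)$.

Then $g_i(S,v)=j(v)-1$. Either $v$ has a neighbour in $X$ or $\delta_X(v)=m$, so $j(v)\ge1$. The first two quantities sum to at most $\deg v$, so $j(v)\le\Delta+m$. Thus (A) holds with $M=\Delta+m-1$.

**Condition (B).** Let $x$ be the indicator vector of an optimal solution $O$. If $X$ is feasible, then $p_i(S)=0$ and (B) holds. So assume that $X$ is infeasible.

Every component $K$ of $G[X]$ has a neighbour in $O\setminus X$. Indeed, suppose $O\cap\Gamma(K)=\emptyset$. Since $O$ is dominating, it meets $K$. Since $O$ is connected, it follows that $O\subseteq K\subseteq X$, and then $X$ is feasible, a contradiction.

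Every vertex $u$ of positive deficit either lies in $O\setminus X$ or has at least $\delta_X(u)$ neighbours in $O\setminus X$. Hence
$$\kappa(X)+D(X)\le\sum_{v\in O\setminus X}j(v)\le|O\cap L_i|+\sum_{v\in O}g_i(S,v),$$
which implies (B).

**Condition (C).** Let $A$ be minimal with $X\cup A$ feasible. If $X=\emptyset$, then $|A|\le n\le3(mn-1)=3P(X)$. So assume $\kappa(X)\ge1$.

For each vertex $u$ of positive deficit, select $u$ itself if $u\in A$, and otherwise select $\delta_X(u)$ of its neighbours in $A$. Adding the selected vertices to $X$ gives an $m$-fold dominating set $Y\subseteq X\cup A$ with
$$|Y\setminus X|\le D(X),\qquad\kappa(Y)\le\kappa(X)+D(X).$$

Suppose $G[Y]$ is disconnected. Let $u_0u_1\dots u_t$ be a shortest path in $G[X\cup A]$ joining two different components of $G[Y]$. Its internal vertices lie outside $Y$. If $t\ge4$, take a neighbour $y\in Y$ of $u_2$. Then one of $u_0u_1u_2y$ and $yu_2\dots u_t$ is a shorter path joining different components. So $t\le3$, and adding at most two vertices of $A$ to $Y$ reduces $\kappa(Y)$.

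Repeating this gives a feasible set between $X$ and $X\cup A$. By minimality of $A$,
$$|A|\le D(X)+2\bigl(\kappa(X)+D(X)-1\bigr)\le3P(X).$$

Lemma 5 gives the ratio $4+\ln\bigl(3(\Delta+m-1)\bigr)<\ln(\Delta+m-1)+5.1$. $\blacksquare$

## 7. Higher connectivity: proof of Theorem 4

We are given a set $R$ of $k$ terminals and integers $0\le r(s,t)\le r_{\max}$ for $s,t\in R$. We want a cheapest $X\supseteq R$ such that $G[X]$ has $r(s,t)$ edge-disjoint $s$–$t$ paths for every pair. Let $O$ be an optimal solution.

We use the augmentation scheme of [WGMV, N]. Start with $X_0=R$. Phase $\ell$ extends $X_{\ell-1}$ to a set $X_\ell$ that meets the requirements $\min(r,\ell)$. We show that each phase adds cost at most $\alpha(d)\,c(O\setminus R)$. Summing over $\ell=1,\dots,r_{\max}$ then proves the theorem.

Fix $\ell$, and set the costs on $X_{\ell-1}$ to zero. Let $\mathcal F$ consist of the supersets of $X_{\ell-1}$ that meet the requirements $\min(r,\ell)$. In this section every subgraph is regarded as having vertex set $V$.

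Let $H\supseteq G[X_{\ell-1}]$ be a subgraph of $G$. Call $U\subseteq V$ *deficient in $H$* if it separates a pair with $r(s,t)\ge\ell$ and fewer than $\ell$ edges of $H$ leave it. By Menger's theorem, $H$ meets the requirements of the phase exactly when no set is deficient. The complement of a deficient set is deficient. Since $G[X_{\ell-1}]$ already has $\ell-1$ edges leaving any deficient set,
$$\text{every edge of $H$ that leaves a set deficient in $H$ belongs to }G[X_{\ell-1}].\tag{4}$$

We use two facts from Williamson, Goemans, Mihail and Vazirani [WGMV].

- **Uncrossing.** If $U$ and $U'$ are deficient in $H$, then either both $U\cap U'$ and $U\cup U'$ are deficient, or both $U\setminus U'$ and $U'\setminus U$ are deficient.
- **Laminar witnesses.** Let $J$ be an inclusion-minimal edge set that has an edge leaving every set deficient in $H$. Then there is a laminar family $\{U_e:e\in J\}$ of deficient sets such that $e$ is the only edge of $J$ leaving $U_e$.

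By uncrossing, a minimal deficient set is contained in, or disjoint from, each deficient set.

**The moats.** Let $\mathcal C_i$ be the family of minimal deficient sets of $G[W_i]$. They are pairwise disjoint and contain terminals. They can be found by computing, for each ordered pair of terminals, the minimum cut with the smallest source side. They lie inside $W_i$, because the vertices outside $W_i$ are isolated nonterminals.

For each moat $K$, at least $\ell$ edges of $G[O]$ leave $K$, and only $\ell-1$ edges of $G[W_i]$ do. So $O\cap\partial K\neq\emptyset$. Lemma 6 gives (A), and it gives (B) for the indicator vector of $O$.

**Condition (C) with $\beta=2$.** Let $X=W_i\cup S$, and let $A$ be minimal with $X\cup A\in\mathcal F$. For each $v\in A\cap L_i$ choose one edge $e_v$ from $v$ to a moat. Let $H$ consist of $G[X]$ and these edges. Let $J$ be a minimal set of further edges of $G[X\cup A]$ such that $H+J$ has no deficient set.

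Every $v\in A\cap L_i$ is incident to an edge of $J$. Otherwise $v$ would be a nonterminal of degree one in $H+J$, and it could be removed from $A$.

Define the *group* of a cluster to be the union of its moats, together with those $v\in A\cap L_i$ for which $e_v$ ends in one of these moats.

We claim that a set $U$ deficient in $H$ splits no group. Such a set is also deficient in $G[W_i]$, so it splits no moat. By (4), no edge $e_v$ leaves $U$, and neither does any edge between a moat $K$ and a vertex of $S\cap\partial K$. These edges link all the parts of a group, which proves the claim.

Take laminar witnesses $\{U_e:e\in J\}$. Let $T$ be the inclusion tree of this family, with $V$ added as the root. Map each vertex to the smallest set of the tree that contains it. An edge $e\in J$ leaves $U_e$ and no other witness, so its two ends map to $U_e$ and to the parent of $U_e$. Hence the degree of a node of $T$ equals the number of ends of edges of $J$ that map to it.

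By the claim, each group maps to a single node. Mark these nodes; there are at most $p_i(S)$ of them. The vertices that map to a node of degree one form either a witness or the complement of a witness. This set is deficient in $G[W_i]$, so it contains a moat, and the node is marked.

Each $v\in A\cap L_i$ is an end of an edge of $J$ and maps to a marked node. Lemma 7 therefore gives $|A\cap L_i|\le2p_i(S)$.

By Lemma 5, the phase adds cost at most $\alpha(d)\,c(O\setminus R)$. $\blacksquare$

## 8. Optimality of the leading constant

Unless P = NP, set cover on $N$ elements has no $(1-\varepsilon)\ln N$-approximation for any fixed $\varepsilon>0$ [DS]. Under the same assumption, set cover with sets of size at most $B$ has no $(\ln B-C\ln\ln B)$-approximation, for an absolute constant $C$ and all sufficiently large $B$ [T]. We recall the standard reduction in a form that keeps degrees small.

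Create a vertex of cost one for each set. Create a *root path* of zero-cost vertices, one for each set and adjacent to that set's vertex. For each element, create a path of zero-cost vertices, one for each set containing the element and adjacent to that set's vertex. Make one end of each path a terminal.

A collection of set vertices, together with all zero-cost vertices, connects the terminals exactly when it is a set cover. Here $k=N+1$ and $\Delta\le\max(3,B+1)$. So it is NP-hard to approximate node-weighted Steiner tree within $(1-\varepsilon)\ln k$, or within $\ln\Delta-O(\ln\ln\Delta)$. The same holds for the more general problems in Theorems 1 and 2.

Now attach a zero-cost leaf to each terminal. Every connected dominating set must contain all the terminals, so its set vertices form a cover. Conversely, a cover together with all zero-cost vertices is a connected dominating set. Thus the lower bound $\ln\Delta-O(\ln\ln\Delta)$ also holds for minimum-weight connected dominating set.

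## References

- **[AKR]** A. Agrawal, P. Klein, R. Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. *SIAM J. Comput.* 24 (1995).
- **[BHL]** M. Bateni, M. Hajiaghayi, V. Liaghat. Improved approximation algorithms for (budgeted) node-weighted Steiner problems. ICALP 2013; arXiv:1304.7530.
- **[DS]** I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014.
- **[GK]** S. Guha, S. Khuller. Improved methods for approximating node weighted Steiner trees and connected dominating sets. *Inform. and Comput.* 150 (1999), 57–74.
- **[GW]** M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.* 24 (1995).
- **[KLLY]** J. Koutsoutis, J. Lerner, R. Levin, J. Yu. Stochastic gradient meets randomized rounding: new algorithms for node-weighted Steiner problems. arXiv:2608.06807 (2026).
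- **[KR]** P. Klein, R. Ravi. A nearly best-possible approximation algorithm for node-weighted Steiner trees. *J. Algorithms* 19 (1995), 104–115.
- **[N]** Z. Nutov. Approximating Steiner networks with node-weights. *SIAM J. Comput.* 39 (2010), 3001–3022.
- **[R+]** L. Ruan, H. Du, X. Jia, W. Wu, Y. Li, K.-I Ko. A greedy approximation for minimum connected dominating sets. *Theoret. Comput. Sci.* 329 (2004).
- **[T]** L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. STOC 2001.
- **[WGMV]** D. Williamson, M. Goemans, M. Mihail, V. Vazirani. A primal-dual approximation algorithm for generalized Steiner network problems. *Combinatorica* 15 (1995).
- **[Z]** A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.
- **[ZR+]** J. Zhou, Y. Ran, P. Pardalos, Z. Zhang, S. Tang, D.-Z. Du. A new approximation algorithm for minimum-weight $(1,m)$-connected dominating set. arXiv:2301.09247 (2023).
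- **[ZZHD]** J. Zhou, Z. Zhang, X. Huang, D.-Z. Du. Approximation algorithm for fault-tolerant virtual backbone in wireless sensor networks. arXiv preprint, April 2016.
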